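# Cell-like maps on 4-manifolds can raise dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every 4-manifold admits a cell-like map onto an infinite-dimensional space. This settles the remaining case of the cell-like mapping problem for manifolds: such maps were known to exist in dimensions at least 5 and not to exist in dimensions at most 3. More precisely, every compactum $Y$ with $\dim_{\mathbb Z}(Y\times Y)\le 3$ is the cell-like image of a compact subset of $\mathbb R^4$ of dimension at most 2.

## 1. Introduction

A *compactum* is a compact metric space. We write $\dim$ for covering dimension and $\dim_G$ for cohomological dimension with coefficients in $G$. A nonempty compact subset of a manifold is *cell-like* if it is null-homotopic in each of its neighborhoods. A proper map is *cell-like* if all its fibers are. The cell-like mapping problem asks whether a cell-like image of an $n$-manifold can have dimension greater than $n$. Such an image is necessarily infinite-dimensional.

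### Previous results

Edwards and Walsh [W] showed that the compacta with $\dim_{\mathbb Z}\le n$ are exactly the cell-like images of compacta of dimension at most $n$. Dranishnikov [D1] constructed an infinite-dimensional compactum with $\dim_{\mathbb Z}\le3$, which gives dimension-raising maps on manifolds of dimension at least 7. He later reached dimension 6 [D2]. Dydak and Walsh reached dimension 5 with the following example.

**Theorem** (Dydak–Walsh [DW]; see also [D3, §7]). *There is an infinite-dimensional compactum $Y$ with $\dim_{\mathbb Z}Y=2$ and $\dim_{\mathbb Z}(Y\times Y)=3$.*

In the other direction, Kozlowski and Walsh [KW] proved that cell-like maps on 3-manifolds do not raise dimension. The lower dimensions are classical.

To my knowledge, dimension 4 has remained open. Mitchell, Repovš and Ščepin [MRS] gave a general position criterion for a cell-like image of a 4-manifold to be finite-dimensional. Daverman–Dranishnikov [DD] and Dydak–Yokoi [DY] excluded dimension raising under asphericity hypotheses.

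### New results

**Theorem A.** *Every nonempty topological 4-manifold admits a cell-like map onto an infinite-dimensional metrizable space. The map can be chosen one-to-one outside a compact set of dimension at most 2 that lies in a prescribed coordinate chart.*

Thus an $n$-manifold admits a dimension-raising cell-like map if and only if $n\ge4$. Theorem A follows from the Dydak–Walsh example and the next result.

**Theorem B.** *Let $Y$ be a compactum with $\dim_{\mathbb Z}(Y\times Y)\le3$, let $h:Y\to\mathbb R^4$ be continuous, and let $\delta>0$. There are a compactum $Z\subset\mathbb R^4$ with $\dim Z\le2$ and a cell-like map $f:Z\to Y$ such that $|z-hf(z)|<\delta$ for all $z\in Z$.*

For finite-dimensional $Y$ one can take $f$ to be a homeomorphism, by the embedding theorem of Dranishnikov–Repovš–Ščepin and Spież [DRS, S]. The content of Theorem B is the infinite-dimensional case.

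There is also a metric consequence. A *contractibility function* for a metric space is a function $\varrho:[0,R)\to[0,\infty)$, continuous at $0$ with $\varrho(0)=0$, such that each ball of radius $t<R$ contracts in the concentric ball of radius $\varrho(t)$.

**Corollary C.** *Every closed connected smooth 4-manifold has a sequence of Riemannian metrics with a common contractibility function whose Gromov–Hausdorff limit is an infinite-dimensional compactum.*

### Method

Our starting point is the construction of Dranishnikov, Ferry and Weinberger [DFW, §3], which builds on [D2]. Acyclicity of Eilenberg–MacLane spaces produces a compactum of small cohomological dimension over both $\mathbb Z/p$ and $\mathbb Z[1/p]$. Using the two coefficient groups together, they fit a cell-like resolution of it into a manifold of dimension one less than general position allows. They then collapse the fibers.

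We use two kinds of coefficients on the two sheets of each double point of a 2-complex in $\mathbb R^4$. On one sheet we replace the relation $r=1$ imposed by a small disc with $r=x^m$. On the other we replace it with $r^m=1$. The new sheets can be made disjoint.

The difficulty particular to dimension four is that this enlarges local fundamental groups by nonabelian kernels, which cohomological dimension does not control. We show that finitely many commutator relations remove the difficulty (Lemma 4). Casson's finger moves [C] supply these relations in $\mathbb R^4$: a finger on either sheet gives a relation for the other. Section 5 carries this out with control, and Section 6 passes to the limit.

Throughout, $(Y,d)$ is a nonempty compactum with $\dim_{\mathbb Z}(Y\times Y)\le3$.

## 2. Cohomology of $Y$

On a compactum, sheaf cohomology agrees with Čech cohomology and commutes with filtered colimits [B]. For locally closed $U\subset Y$, let $\mathbb Z_U$ be the constant sheaf on $U$ extended by zero.

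**Lemma 1.** *Let $\mathcal A$ be a sheaf of abelian groups on $Y$.*

(a) *$H^k(Y;\mathcal A)=0$ for $k\ge3$.*

(b) *$H^2(Y;\mathcal A)=0$ if all stalks are torsion groups, or if all stalks are divisible.*

*Proof.* Let $\mathbb F$ be $\mathbb Q$ or $\mathbb Z/p$. The product formula over a field [D3, Proposition 3.3] gives
$$2\dim_{\mathbb F}Y=\dim_{\mathbb F}(Y\times Y)\le\dim_{\mathbb Z}(Y\times Y)\le3,$$
so $\dim_{\mathbb F}Y\le1$. For open $U$, the universal coefficient formula then shows that $H^k(Y;\mathbb Z_U)=H^k_c(U;\mathbb Z)$ is a divisible torsion group for $k\ge2$. For $k\ge3$ it is also torsion-free, and hence zero.

Part (a) follows by a standard argument. The class of sheaves satisfying (a) is closed under extensions, filtered unions, and quotients by subsheaves in the class. It therefore contains $\mathbb Z_U$ for all locally closed $U$. A subsheaf $\mathcal R\subset\mathbb Z_Y$ has stalks $n(y)\mathbb Z$ with $n(y)\ge0$. The sets $U_n=\{y:0<n(y)\le n\}$ are open, and they filter $\mathcal R$ with quotients isomorphic to $\mathbb Z_{U_n\setminus U_{n-1}}$. So $\mathcal R$ belongs to the class. So does every sheaf generated by one local section, since it has the form $\mathbb Z_U/\mathcal R$. Every sheaf is a filtered union of iterated extensions of these.

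For (b), write $\mathcal A$ as a quotient of a direct sum of sheaves $\mathbb Z_U$ with $U$ open. By (a), $H^2$ is right exact, so $H^2(Y;\mathcal A)$ is always a divisible torsion group. It therefore vanishes if $\mathcal A$ has finite exponent or is a sheaf of $\mathbb Q$-vector spaces. A sheaf with torsion stalks is a filtered union of sheaves of finite exponent. A sheaf with divisible stalks becomes a sheaf of $\mathbb Q$-vector spaces after dividing by its torsion subsheaf. ∎

## 3. Carriers and selections

A *carrier* in a space $X$ is a family of subsets $C(y)\subset X$, $y\in Y$, such that $\{y:T\subset C(y)\}$ is open for every compact $T\subset X$. It is *finite* if it has finitely many values and, for each $y$, we have $C(y')\supset C(y)$ for all $y'$ near $y$.

Let $\mathcal U=\{U_i\}$ be a finite open cover of $Y$, with nerve $\mathcal N(\mathcal U)$. For a simplex $\sigma$ put $U_\sigma=\bigcap_{i\in\sigma}U_i$. Let $\Delta_y$ be the simplex spanned by $\{i:y\in U_i\}$.

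**Definition.** A *$k$-selection* of $C$ is a map $s:\mathcal N(\mathcal U)^{(k)}\to X$, for some $\mathcal U$, such that for every $y$ the restriction $s|\Delta_y^{(k)}$ is a null-homotopic map into $C(y)$.

To *refine* $s$ means to compose it with the simplicial projection $p:\mathcal N(\mathcal V)\to\mathcal N(\mathcal U)$ of a finite refinement $\mathcal V$. We use the following principle.

> Given an open cover $\mathcal W_\sigma$ of each $U_\sigma$, one can choose $\mathcal V$ and $p$ so that every $V_\tau$ lies in a member of $\mathcal W_{p(\tau)}$.

To see this, shrink $\mathcal U$ to an open cover $\{U_i'\}$ with $\overline{U_i'}\subset U_i$. Take a refinement of $\{U_i'\}$ whose mesh is less than a Lebesgue number of each $\mathcal W_\sigma$ on $\bigcap_{i\in\sigma}\overline{U_i'}$.

A null-homotopy of a loop in $C(y)$ also lies in $C(y')$ for $y'$ near $y$. The principle therefore gives:

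> **(E)** After refinement, a 1-selection extends to the 2-skeleton so that $s(\Delta_y^{(2)})\subset C(y)$ for all $y$.

**Lemma 2.** *Let $k\in\{1,2\}$, let $C$ be a carrier, and let $s:\mathcal N(\mathcal U)^{(k)}\to X$ satisfy $s(\Delta_y^{(k)})\subset C(y)$ for all $y$. Suppose abelian subgroups $G_i(y)\subset\pi_k(C(y),s(i))$ are given for $y\in U_i$, with these properties.*

1. *$G_i(y)$ contains $s_*\pi_k(\Delta_y^{(k)},i)$. Transport along the image of an edge $ij$ of $\Delta_y$ carries $G_j(y)$ onto $G_i(y)$.*
2. *A based sphere representing an element of $G_i(y)$ also represents an element of $G_i(y')$ for $y'$ near $y$.*
3. *If $k=1$, the groups $G_i(y)$ are all torsion or all divisible.*

*Then $C$ has a $k$-selection.*

*Proof.* Loops in $\Delta_y^{(k)}$ act trivially on $G_i(y)$. For $k=1$ they act by conjugation by elements of this abelian group. For $k=2$ they are null-homotopic. Hence the groups $G_i(y)$, $i\in\Delta_y$, are canonically identified with one group $\mathcal A_y$.

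These groups are the stalks of a sheaf $\mathcal A$, whose sections are the families locally represented by a single based sphere. This uses property 2 and the fact that homotopies in $C(y)$ persist near $y$.

The map $s_*$ factors through the Hurewicz homomorphism and gives
$$s_y:Z_k(\Delta_y)=H_k(\Delta_y^{(k)})\longrightarrow\mathcal A_y .$$
For an oriented $(k+1)$-simplex $\sigma$, put $o(\sigma)(y)=s_y(\partial\sigma)$ for $y\in U_\sigma$. This defines an alternating Čech $(k+1)$-cocycle with values in $\mathcal A$. Refining $s$ leaves $\mathcal A$ unchanged and pulls back $o$. By Lemma 1, after refinement $o$ is the coboundary of a $k$-cochain $b$.

Refine again so that each $b(\tau)$ is represented by a single sphere lying in $\bigcap_{y\in U_\tau}C(y)$. Change $s$ on each $k$-simplex $\tau$, relative to its boundary, by subtracting that sphere. The homomorphism $s_y$ is replaced by $z\mapsto s_y(z)-b(z)(y)$. This vanishes on boundaries, which generate $Z_k(\Delta_y)$. Since $\Delta_y^{(k)}$ is homotopy equivalent to a wedge of $k$-spheres, the new map is a $k$-selection. ∎

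**Lemma 3.** *A carrier with a 1-selection has a 2-selection.*

*Proof.* Use (E), and apply Lemma 2 with $G_i(y)=\pi_2(C(y),s(i))$. ∎

A *$Y$-complex* is a CW complex $K$ with a carrier by subcomplexes $K(y)$. A 1-selection of a $Y$-complex can be made cellular, by cellular approximation in the subcomplexes $\bigcap_{y\in U_\sigma}K(y)$. When we attach cells to a $Y$-complex, we put a new cell in the subcomplex over $y$ exactly when its attaching map lies there.

**Lemma 4** (replacing a disc). *Let $K$ be a finite 2-dimensional $Y$-complex with a 1-selection. Let $D$ be an open 2-cell attached along an edge loop $r$ based at a vertex $v$. Suppose $D\subset K(y)$ whenever $v\in K(y)$. Put $K^-=K\setminus D$.*

(R) *There are $m\ge1$ and finitely many edge loops $\gamma_j$ in $K$ at $v$ such that the following $Y$-complex has a 1-selection: $K^-$ with a new loop $x$ at $v$ and 2-cells attached along*
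$$x^mr^{-1},\qquad [x,\gamma_jx\gamma_j^{-1}].$$

(T) *For every $m\ge1$ there are finitely many edge loops $\gamma_j$ in $K$ at $v$ such that the following $Y$-complex has a 1-selection: $K^-$ with 2-cells attached along*
$$r^m,\qquad [r,\gamma_jr\gamma_j^{-1}].$$

*Proof.* Put $x_1=r$. We first build an infinite $Y$-complex $\widetilde K\supset K^-$. Let $\gamma$ range over all edge loops in $K$ at $v$.

- In case (R), attach loops $x_2,x_3,\dots$ at $v$. Attach 2-cells along $x_n^nx_{n-1}^{-1}$ for $n\ge2$, and along all $[x_n,\gamma x_n\gamma^{-1}]$ for $n\ge1$.
- In case (T), attach 2-cells along $x_1^m$ and along all $[x_1,\gamma x_1\gamma^{-1}]$.

The identity of $K^-$ extends to a map $\widetilde K\to K$ sending each $\widetilde K(y)$ into $K(y)$. It collapses the new loops to $v$ and sends each new 2-cell into $\overline D$ or the corresponding $\overline D\cup\gamma$.

Consider the kernel of $\pi_1(\widetilde K(y),w)\to\pi_1(K(y),w)$ at a vertex $w$. It is trivial unless $v\in K(y)$ and $w$ lies in the component of $v$. For $w=v$ it is the normal closure of the $x_n$. This normal closure is generated by the elements $\gamma x_n\gamma^{-1}$ with $\gamma\subset K(y)$. Indeed, the subgroup they generate contains the $x_n$ and is normalized by all these $\gamma$.

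Any two of the $x_n$ are powers of a common one, so the commutator relations imply that these generators commute. The kernel is therefore abelian. It is divisible in case (R) and annihilated by $m$ in case (T).

Regard a cellular 1-selection of $K$ as a map into $\widetilde K$, and apply Lemma 2 with these kernels as the groups $G_i(y)$. We obtain a 1-selection of $\widetilde K$. The extension given by (E) has compact image. Hence some finite subcomplex of $\widetilde K$ containing $K^-$ has a 1-selection. This proves (T).

In case (R), suppose this subcomplex involves only $x_1,\dots,x_n$ and the loops $\gamma_j$. Put $m=n!$. The identity of $K^-$ and the substitutions $x_i\mapsto x^{n!/i!}$, $2\le i\le n$, extend to a carrier-preserving map into the complex in (R). Compose the selection with this map. ∎

## 4. Two local constructions in dimension four

We take maps and homotopies of complexes into $\mathbb R^4$ to be piecewise smooth. Images of finite 2-complexes then have dimension at most 2, and they miss arcs in general position.

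Fix $m\ge1$. Let $P_+$ and $P_-$ be the presentation complexes
$$P_+=\langle r_+,x_+\mid x_+^mr_+^{-1}\rangle,\qquad P_-=\langle r_-\mid r_-^m\rangle ,$$
and put $x_-=r_-$. Let $Q$ be a closed round ball about $0$ in $\mathbb C^2$. Identify $r_+$ and $r_-$ with the circles in which $\partial Q$ meets $\mathbb C\times0$ and $0\times\mathbb C$.

The next lemma is a version of the disjoint membranes used in embedding theory (compare [MR, S]). We add two balls in which finger moves will start.

**Lemma 5** (splitting a double point). *There are disjoint sets $A_\pm\subset Q$, each a piecewise smooth image of a finite 2-complex, disjoint closed balls $B_\pm\subset\operatorname{int}Q$, and maps $g_\pm:P_\pm\to A_\pm$, with these properties.*

1. *$A_\pm\cap\partial Q=r_\pm$, and $g_\pm$ is the identity on $r_\pm$.*
2. *$F_\pm:=B_\pm\cap A_\mp$ is a smooth, properly embedded, unknotted disc in $B_\pm$.*
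3. *The loop $g_\pm(x_\pm)$ lies in $A_\pm\setminus F_\mp$ and is freely homotopic there to a loop in $\operatorname{int}B_\pm$.*

*Proof.* Let $Q$ have radius 6. In the unit sphere $S^3$ put $a=S^1\times0$ and $b=0\times S^1$, so that $r_+=6a$ and $r_-=6b$. Base $r_+$ at $(-6,0)$. The curve
$$u(t)=(e^{it},e^{imt})/\sqrt2$$
is an unknot in $S^3$ with linking number $m$ with $a$. It is homotopic to $b^m$ in $S^3\setminus a$.

Let $B_+$ be the ball of radius 2 about $0$, and let $F_+\subset B_+$ be an unknotted disc bounded by $2u$. The group $\pi_1(B_+\setminus F_+)\cong\mathbb Z$ is detected by linking number. Hence $2a$ is homotopic in $B_+\setminus F_+$ to $\mu^m$ for some loop $\mu$ in $\operatorname{int}B_+$.

Let $A_+$ be the union of the image of this homotopy and the radial annulus $[2,6]\cdot a$. Send $x_+$ to $\mu$, joined to $(-6,0)$ by the track of the base point. This extends to $g_+:P_+\to A_+$.

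Let $B_-$ be the ball of radius $1/2$ about $(4,0)$. It meets $A_+$ in a flat disc $F_-$, which $g_+(x_+)$ misses. Let $A_-$ be the union of:

- the radial annulus $[3,6]\cdot b$;
- the track of a homotopy from $b^m$ to $u$ in $S^3\setminus a$, performed as the radius decreases from 3 to 2;
- the disc $F_+$;
- the image of a homotopy in $4S^3\setminus4a$ from $4b$ to a small meridian of $4a$ in $\operatorname{int}B_-$.

The first three pieces define $g_-$. The first and fourth give property 3 for $x_-$. The set $A_-\setminus F_+$ misses both $B_+$ and $\mathbb C\times0$. Thus $A_-\cap B_+=F_+$ and $A_+\cap A_-=\emptyset$. ∎

The second construction is Casson's finger move [C]. In $\mathbb R^4$, with coordinates $(t,u_1,u_2,u_3)$, put
$$E_0=\{t=0,\ u_3=0\},\qquad E_1=\{t=1,\ u_1=0\},\qquad\alpha=[0,1]\times\{0\}.$$
Let $\beta(u_1,u_2)\ge0$ be a smooth function that is positive exactly on a small open disc about $0$, with $\beta(0)>1$. The *finger move* pushes $E_0$ in the $t$-direction onto
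$$E_0'=\{t=\beta(u_1,u_2),\ u_3=0\}.$$
The *finger* is the compact disc $\Phi\subset E_0'$ lying over the support of $\beta$. It can be chosen inside any neighborhood of $\alpha$.

**Lemma 6** (Casson). *The group $\pi_1(\mathbb R^4\setminus(E_0'\cup E_1))$ is abelian.*

*Proof.* Write $E_0'=S\times0$ and $E_1=\ell\times\mathbb R$, where $S\subset\mathbb R^3$ is the graph of $\beta$ and $\ell$ is a line. The complement is the union of the two open sets
$$\big((\mathbb R^3\setminus\ell)\times\{\pm u_3>0\}\big)\ \cup\ \big((\mathbb R^3\setminus(\ell\cup S))\times\mathbb R\big).$$
Each is homotopy equivalent to $\mathbb R^3\setminus\ell$. Let $\mu_\pm$ be their meridian generators. Their intersection has two components, one on each side of $S$. Each component contains a meridian of $\ell$, because $\ell$ has points on both sides of $S$. By van Kampen's theorem the group is generated by $\mu_+,\mu_-$ and one further element $w$, and the relations $\mu_+=\mu_-$ and $w\mu_+w^{-1}=\mu_-$ hold. ∎

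## 5. The inductive step

For a carrier $O$ put
$$O^*(y)=\bigcup\{O(y'):O(y')\cap O(y)\ne\emptyset\}.$$
When $\varepsilon>0$ is fixed, write $C[y]=\bigcup_{d(y',y)\le2\varepsilon}C(y')$ for any family of sets $C$.

**Proposition 7.** *Let $O$ be a finite carrier by open subsets of $\mathbb R^4$ that has a 1-selection. For every sufficiently small $\varepsilon>0$ there is a finite carrier $C$, by compact subsets of $\mathbb R^4$ of dimension at most 2, that has a 1-selection and satisfies:*

(a) *if $C(y)\cap C(y')\ne\emptyset$, then $d(y,y')<\varepsilon$;*

(b) *$C[y]$ is contained in $O^*(y)$ and is null-homotopic there.*

*Proof.* We build a 2-complex $L$ that records position in $Y$, and a compact set in $\mathbb R^4$ with a continuous labeling by points of $L$. The labeling will give both conclusions.

**Step 1. A generic 2-complex.** By Lemma 3, $O$ has a 2-selection $s$ on some cover $\mathcal U$. Let $\varepsilon$ be so small that every closed $3\varepsilon$-ball lies in a member of $\mathcal U$. Let $\mathcal V$ be a finite cover by nonempty open sets of diameter less than $\varepsilon$. Define $p:\mathcal N(\mathcal V)\to\mathcal N(\mathcal U)$ by assigning to each $V$ a member of $\mathcal U$ containing its closed $2\varepsilon$-neighborhood.

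Let $L=\mathcal N(\mathcal V)^{(2)}$, with carrier $L(y)=\Delta_y^{(2)}$. The inclusion of the 1-skeleton is a 1-selection of $L$. The projection $p$ sends $L[y]$ into the simplex of $\mathcal N(\mathcal U)$ associated with $y$. So $sp$ restricts to a null-homotopic map $L[y]\to O(y)$.

There are only finitely many pairs $(L[y],O(y))$, so this remains true for a close general position approximation $g:L\to\mathbb R^4$ of $sp$. We take $g$ linear on the simplices of a subdivision, and injective apart from finitely many transverse double points between interiors of triangles.

Fix a metric on $L$, and let $L^+(y)$ be the open $\theta$-neighborhood of $L(y)$. If $L(y)$ meets $L(y')$, then $y$ and $y'$ lie in a common member of $\mathcal V$. By finiteness we can choose $\theta,\eta>0$ so that the following hold.

> **(1)** If $L^+(y)\cap L^+(y')\ne\emptyset$, then $d(y,y')<\varepsilon$.
>
> **(2)** If $\lambda:T\to L^+[y]$ and $\psi:T\to\mathbb R^4$ are maps of any space $T$ with $|\psi-g\lambda|<\eta$, then $\psi$ is a null-homotopic map into $O(y)$.

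For (2), arrange that $g|L^+[y]$ is null-homotopic in $O(y)$ and that $O(y)$ contains the $\eta$-neighborhood of its image. Then use the straight-line homotopy from $\psi$ to $g\lambda$.

**Step 2. Replacing the discs at the double points.** Let $e$ range over the preimages in $L$ of the double points, and let $\bar e$ be the other point with $g(\bar e)=g(e)$. Near each double point choose affine coordinates in which the two sheets are the coordinate planes of $\mathbb C^2$, and choose a small round ball $Q_e=Q_{\bar e}$. These balls are disjoint for distinct double points, and $g^{-1}(Q_e)$ consists of two discs $D_e$ and $D_{\bar e}$.

Take the balls to have diameter less than $\eta$, and so small that there is a map $\kappa:L\to L$ with the following properties: it sends each simplex of $L$ into itself, it collapses a neighborhood of each $D_e$ to $e$, and $|g\kappa-g|<\eta$. The map $g$ embeds
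$$\Gamma=L\setminus\bigcup_e\operatorname{int}D_e .$$

Subdivide $L$ as a CW complex so that each $D_e$ is a closed 2-cell, with boundary loop $r_e$ based at a vertex $v_e$. Since $D_e$ lies inside a triangle, the conditions $v_e\in L(y)$, $e\in L(y)$ and $D_e\subset L(y)$ are equivalent.

Treat the double points one after another. At each, apply Lemma 4(R) to one of the two discs. Then apply Lemma 4(T) to the other disc, with the integer $m$ just obtained. The result is a finite $Y$-complex with a 1-selection,
$$K=K_1\cup c_1\cup\dots\cup c_k,\qquad K_1=\Gamma\cup\bigcup_eP_e .$$
At each double point, $P_e$ and $P_{\bar e}$ are copies of $P_+$ and $P_-$ in some order, with distinguished loops $x_e$ and $x_{\bar e}$. We have $P_e\subset K_1(y)$ exactly when $e\in L(y)$.

The 2-cell $c_j$ is attached along $[x_e,\gamma_jx_e\gamma_j^{-1}]$, for some $e=e_j$ and some edge loop $\gamma_j$ in $K_1$ at $v_e$. It lies in $K(y)$ exactly when $\gamma_j\subset K_1(y)$. Discard any $c_j$ that lies in no $K(y)$. For each remaining $j$ choose $y_j$ with $c_j\subset K(y_j)$.

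**Step 3. Two labelings.** Apply Lemma 5 at each double point. This gives sets $A_e$, balls $B_e$ and discs $F_e=B_e\cap A_{\bar e}$. Put
$$\Sigma=g(\Gamma)\cup\bigcup_eA_e,\qquad F=\bigcup_eF_e .$$
The map $g|\Gamma$ extends to $g_1:K_1\to\Sigma$, with $g_1(P_e)\subset A_e$ and $g_1(K_1^{(1)})\subset\Sigma\setminus F$.

Define a continuous map $\rho:\Sigma\to L$ by $\rho=\kappa g^{-1}$ on $g(\Gamma)$ and $\rho=e$ on $A_e$. Then
$$|g\rho(z)-z|<\eta,\qquad \rho g_1(K_1(y))\subset L(y).\tag{3}$$

Choose disjoint compact neighborhoods $R_e$ of the $A_e$ in $\mathbb R^4$, so small that $\rho=e$ on $R_e\cap\Sigma$. Set $\rho=e$ on $R_e$. Since $L$ is an ANR, $\rho$ then extends over an open neighborhood $W$ of $\Sigma$. Shrink $W$ so that the inequality in (3) holds on $W$ and $W\cap Q_e\subset R_e\cup R_{\bar e}$.

We need a second labeling, which gives all of $\operatorname{int}B_e$ the label $e$. Define open sets
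$$W'=W\setminus\bigcup_e(B_e\cap R_{\bar e}),\qquad\Omega=W'\cup\bigcup_e\operatorname{int}B_e .$$
Define $\omega:\Omega\to L$ by $\omega=\rho$ on $W'$ and $\omega=e$ on $\operatorname{int}B_e$. These formulas agree on overlaps, because $W'\cap B_e\subset R_e$. Thus $\omega$ is continuous, and
$$\Sigma\setminus F\subset\Omega,\qquad\omega=\rho\ \text{ on }\Sigma\setminus F,\qquad|g\omega(z)-z|<\eta.\tag{4}$$
On $\operatorname{int}F_e$ the labels differ: $\rho=\bar e$ and $\omega=e$.

For each $j$ define the open set
$$\Omega_j=\{z\in\Omega:\operatorname{dist}(\omega(z),\rho g_1(\gamma_j))<\theta\}.$$
For $e=e_j$ it contains $g_1(\gamma_j)$, $A_e\setminus F$ and $\operatorname{int}B_e$. By (3),
$$c_j\subset K(y)\quad\Longrightarrow\quad\omega(\Omega_j)\subset L^+(y).\tag{5}$$

**Step 4. Realizing the commutator cells.** Fix $j$ and put $e=e_j$. Let $f_j:S^1\vee S^1\to\Sigma\setminus F$ be given by the loops $g_1(x_e)$ and $g_1(\gamma_jx_e\gamma_j^{-1})$. By property 3 of Lemma 5, $f_j$ is homotopic in $\Omega_j\setminus F$ to a pair $(\mu,\zeta\mu\zeta^{-1})$. Here $\mu$ is a loop in $\operatorname{int}B_e\setminus F_e$, and $\zeta$ is a loop in $\Omega_j\setminus F$.

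Choose paths $\xi_0,\xi_1$ from two distinct points of $\operatorname{int}F_e$ to the base point of $\mu$. They should leave $F_e$ normally and then stay in $\operatorname{int}B_e\setminus F_e$. The fundamental group of this last set is infinite cyclic, generated by any meridian. So for each $i=0,1$, the loop $\mu$ is homotopic there to a power of an arbitrarily small meridian at the start of $\xi_i$, joined to the base point along $\xi_i$.

Perturb $\xi_0\zeta\xi_1^{-1}$, keeping its interior in $\Omega_j\setminus F$, to a smooth embedded arc $\alpha_j$. By general position, we can make the arcs $\alpha_1,\dots,\alpha_k$ disjoint and let them meet $\Sigma$ only at their endpoints. The preceding paragraph shows that $f_j$ can be homotoped, within $\Omega_j\setminus F$, into any neighborhood of $\alpha_j$.

Near a point of $\operatorname{int}F_e$, the set $\Sigma$ coincides with $F_e$. Hence there are disjoint open tubular neighborhoods $N_j\subset\Omega_j$ of the arcs such that $N_j\cap\Sigma\subset\operatorname{int}F_{e_j}$ and
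$$(N_j,\ N_j\cap\Sigma,\ \alpha_j)\cong(\mathbb R^4,\ E_0\cup E_1,\ \alpha).$$

Choose a homotopy $H_j$ in $\Omega_j\setminus F$ from $f_j$ to a map $f_j'$ into $N_j\setminus F$. The map $f_j$ misses all the arcs. By general position we may assume that $H_j$ also misses all the arcs.

Now perform a finger move in each $N_j$. Choose the finger $\Phi_j$ so close to $\alpha_j$ that it misses the images of $H_1,\dots,H_k$. Together these moves define a map $\varphi:\Sigma\to\mathbb R^4$. It is the identity off $F$, and it identifies two points only if they lie in the same disc $F_e$.

The map $f_j'$ lands in $N_j\setminus\varphi(\Sigma)$, whose fundamental group is abelian by Lemma 6. So $f_j'$ extends to a map of the torus into $N_j\setminus\varphi(\Sigma)$. Let $S_j$ be the union of the images of this torus map and of $H_j$. It is compact, of dimension at most 2, and
$$S_j\subset\Omega_j,\qquad S_j\cap\varphi(\Sigma)\subset\Sigma\setminus F,\qquad S_j\cap\Phi_i=\emptyset\ \text{ for all }i.\tag{6}$$

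The two loops of $f_j=\varphi f_j$ commute in $\pi_1(S_j)$. Therefore $\varphi g_1$ extends to a map
$$g_2:K\to\Sigma':=\varphi(\Sigma)\cup\bigcup_jS_j,\qquad g_2(c_j)\subset S_j .$$
Put $C(y)=g_2(K(y))$. This is a finite carrier by compact sets of dimension at most 2. Composing a 1-selection of $K$ with $g_2$ gives a 1-selection of $C$.

**Step 5. Proof of (a).** Since $\rho$ is constant on each $F_e$, it descends to a continuous map on $\varphi(\Sigma)$. By (4) and (6), this map agrees with $\omega$ on $S_j\cap\varphi(\Sigma)$. Pasting over finitely many compact sets gives a continuous map
$$\lambda:\Sigma'\to L,\qquad\lambda\varphi=\rho\ \text{ on }\Sigma,\qquad\lambda=\omega\ \text{ on each }S_j .$$
By (3) and (5), $\lambda(C(y))\subset L^+(y)$. Now (1) gives (a).

**Step 6. Proof of (b).** Put $\Sigma^\circ=(\Sigma\cap\varphi(\Sigma))\cup\bigcup_jS_j$. Then $\Sigma'$ is the union of the compact set $\Sigma^\circ$ and the disjoint fingers $\Phi_j$. By (6), $\Phi_j\cap\Sigma^\circ\subset N_j\cap\Sigma$. On $\Sigma^\circ$ we have $|g\lambda(z)-z|<\eta$. On $\Phi_j$ the map $\lambda$ is constant, with value $\bar e_j$.

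By (2), (4) and (5), the inclusion of $\Omega_j$ is a null-homotopic map into $O(y_j)$. Hence $\alpha_j$ is homotopic in $O(y_j)$, relative to its endpoints, to a path in $\operatorname{int}B_{e_j}$. Also, $N_j$ strongly deformation retracts onto $(N_j\cap\Sigma)\cup\alpha_j$. It follows that the inclusion $N_j\to O(y_j)$ is homotopic, relative to $N_j\cap\Sigma$, to a map into $B_{e_j}$.

Apply this homotopy to $\Phi_j$ for every $j$, keeping $\Sigma^\circ$ fixed. We obtain a homotopy from the inclusion of $\Sigma'$ to a map $\psi:\Sigma'\to\mathbb R^4$. It satisfies $|\psi-g\lambda|<\eta$ everywhere, since on $\Phi_j$ both maps take values in $Q_{e_j}$.

Fix $y$. Since $\lambda(C[y])\subset L^+[y]$, statement (2) shows that $\psi|C[y]$ is a null-homotopic map into $O(y)$. It remains to check that the homotopy from the inclusion of $C[y]$ to $\psi|C[y]$ stays in $O^*(y)$.

A point $z\in C[y]\cap\Sigma^\circ$ stays fixed at $\psi(z)\in O(y)$. A point $z\in C[y]\cap\Phi_j$ moves within $O(y_j)$, and it ends at $\psi(z)\in O(y)$. In that case $O(y_j)$ meets $O(y)$, so $O(y_j)\subset O^*(y)$. This proves (b). ∎

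## 6. Proofs of the main results

*Proof of Theorem B.* Cover $h(Y)$ by finitely many open balls of radius $\delta/6$, and let $O_0(y)$ be the union of those containing $h(y)$. This is a finite carrier, and $O_0(y)$ is star-shaped about $h(y)$. The preimages of the balls cover $Y$. Mapping the 1-skeleton of their nerve linearly, with vertices sent to centers, gives a 1-selection. The set $O_0^*(y)$ lies in the open $\delta$-ball about $h(y)$.

We construct finite carriers $O_n$ by open sets, each with a 1-selection. Given $O_{n-1}$, apply Proposition 7 with some $\varepsilon_n<1/n$ to obtain $C_n$. Let $O_n(y)$ be the open $\delta_n$-neighborhood of $C_n(y)$, and put
$$T_n(y)=\bigcup_{d(y',y)\le2\varepsilon_n}\overline{O_n(y')}.$$
This union has finitely many distinct terms, so $T_n(y)$ is compact. It is nonempty because $O_n$ has a 1-selection. For small enough $\delta_n>0$:

- **(i)** if $\overline{O_n(y)}\cap\overline{O_n(y')}\ne\emptyset$, then $d(y,y')<\varepsilon_n$;
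- **(ii)** $T_n(y)$ is contained in $O_{n-1}^*(y)$ and is null-homotopic there;
- **(iii)** $\bigcup_yT_n(y)$ is covered by finitely many open sets of diameter less than $1/n$, with no point in more than three of them.

Indeed, only finitely many sets are involved. For (ii), a null-homotopy of a compact set in an open subset of $\mathbb R^4$ extends to a neighborhood of that set. For (iii), the compactum $\bigcup_yC_n(y)$ has dimension at most 2.

By (i), $O_n^*(y')\subset T_n(y)$ whenever $n\ge1$ and $d(y,y')\le\varepsilon_n$. Together with (ii), this gives
$$d(y,y')\le\varepsilon_n\ \Longrightarrow\ T_{n+1}(y')\subset T_n(y),\ \text{ and this inclusion is null-homotopic.}\tag{7}$$

Put $Z_y=\bigcap_{n\ge1}T_n(y)$. It is a nonempty compactum. Every neighborhood of $Z_y$ contains some $T_n(y)$, so (7) shows that $Z_y$ is cell-like. If $T_n(y)$ meets $T_n(y')$, then $d(y,y')<5\varepsilon_n$ by (i). Hence the sets $Z_y$ are pairwise disjoint.

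The set $\widehat Z=\{(y,z):z\in Z_y\}$ is closed in $Y\times\mathbb R^4$. To see this, suppose $(y_i,z_i)\in\widehat Z$ converges to $(y,z)$. For each $n$ and all large $i$, (7) gives $z_i\in T_{n+1}(y_i)\subset T_n(y)$. So $z\in T_n(y)$ for all $n$.

Since $\widehat Z$ is also bounded, it is compact. Its projection to $\mathbb R^4$ is injective, and hence a homeomorphism onto $Z=\bigcup_yZ_y$. The other projection defines a continuous map $f:Z\to Y$ with fibers $Z_y$, so $f$ is cell-like. By (iii), $\dim Z\le2$. Finally, $Z_y\subset O_0^*(y)$ gives $|z-hf(z)|<\delta$. ∎

*Proof of Theorem A.* Let $Y$ be the Dydak–Walsh compactum. Take $f:Z\to Y$ from Theorem B, with $h$ constant. Identify $\mathbb R^4$ with an open ball in the prescribed chart of the 4-manifold $M$. The fibers of $f$ and the points of $M\setminus Z$ form an upper semicontinuous decomposition of $M$ into cell-like compacta. The quotient $X=M\cup_fY$ is therefore metrizable, and $M\to X$ is cell-like. Since $X$ contains a copy of $Y$, it is infinite-dimensional. ∎

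*Proof of Corollary C.* We use the theorem of Ferry–Okun [FO] and Moore [M], as in [DFW, §6]. If $X$ is a cell-like image of a closed connected smooth manifold $M$ of dimension at least 3, then $X$, with a suitable metric, is a Gromov–Hausdorff limit of Riemannian metrics on $M$ with a common contractibility function. Apply this to the map in Theorem A. ∎
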